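\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}{\sc Lemma}
\newtheorem{proposition}{\sc Proposition}
\newtheorem{remark}{\sc Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Outer billiards on quadrilaterals]{Outer billiards on quadrilaterals: the structure of bounded orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the bounded orbits of the outer billiard about an arbitrary convex quadrilateral. Every orbit is periodic, or dense in a finite union of polygons or segments, or unbounded in both time directions. Thus the fractal bounded orbits of the regular pentagon have no analogue with four sides. For a table with algebraically independent coordinates, uniform boundedness of the orbits through a given square survives perturbation of the table. On infinitely many resonant arcs of tables, apart from countably many points, all bounded orbits are periodic and an unbounded one-sided orbit is exhibited.
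\end{abstract}
\maketitle

\section{Introduction.}

Outer billiards was introduced by B.~Neumann in the 1950s, and Moser \cite{M} promoted it as a model for the stability problem of celestial mechanics. A point outside a convex table is reflected in the point where its tangent ray touches the table, and the construction is repeated.

If the table is smooth enough and has positive curvature, KAM theory provides invariant curves and all orbits are bounded \cite{D}. Without these assumptions stability can fail. Unbounded orbits were found by Schwartz for irrational kites \cite{S1,S2}, by Dolgopyat and Fayad for the half-disk \cite{DF}, and recently by Sorrentino for generic centrally symmetric $C^1$ tables \cite{So}.

For a polygon the map is a discontinuous piecewise isometry, and even the bounded orbits are poorly understood. They are periodic for lattice polygons \cite{VS,Ko,GS}, while for the regular pentagon some of them fill a fractal \cite{T}. All triangles are affinely equivalent to a lattice triangle, so the first open case is that of quadrilaterals.

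Two one-parameter families of quadrilaterals, trapezoids and kites, have been studied in depth. They behave quite differently. The last chapter of \cite{S2} explores general quadrilaterals experimentally and leaves open the problem of a description that covers both families.

In this article we give such a description of the bounded orbits, valid for every convex quadrilateral and every orbit. We then apply it to the stability problem. We do not settle Schwartz's conjecture that almost every polygon has unbounded orbits.

\section{Polygonal tables and the $(A,B)$-family.}

Let $Q$ be a convex polygon. For $z\notin Q$ put $Tz=2v-z$, where $v$ is the vertex such that $Q$ lies to the right of the ray from $z$ through $v$. This is undefined on finitely many rays. A point and its orbit are called \emph{regular} if all forward and backward iterates are defined. We recall three examples.

\subsubsection*{Example 1: Trapezoids}
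Genin \cite{G} showed that all orbits are bounded, and that non-periodic orbits occur.

\subsubsection*{Example 2: Kites}
Schwartz \cite{S2} studied the \emph{special} orbits, which lie on one discrete family of lines. Each of them is periodic or unbounded in both directions. For the Penrose kite he extended this dichotomy to all orbits, by a computer-assisted renormalization \cite{S4}.

\subsubsection*{Example 3: The regular pentagon}
All orbits are bounded, and the non-periodic ones lie in a self-similar set of zero area \cite{T}.

\subsection*{The $(A,B)$-family}
Outer billiards commutes with orientation-preserving affine maps. By normalizing the largest triangle spanned by three vertices, we bring any convex quadrilateral to the form
\[
v_0=(0,0),\quad v_1=(\tfrac12,0),\quad v_2=\tfrac12w,\quad v_3=(0,\tfrac12),
\]
where $w=(A,B)$ and $0<A,B\le1<A+B$. Kites correspond to $A=B$, trapezoids to $A=1$ or $B=1$, and the square to $A=B=1$.

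The map $S=T^2$ is a piecewise translation, and
\begin{equation}\label{eq:step}
Sz-z\in\rho w+\Z^2,\qquad \rho\in\{-1,0,1\}.
\end{equation}
Let $\Lambda=\Z^2+\Z w$, and let $\kappa$ be the dimension of the span of $1,A,B$ over $\mathbb Q$. There are three cases.
\begin{itemize}
\item $\kappa=1$. The group $\Lambda$ is discrete, so bounded orbits are periodic.
\item $\kappa=2$. Its closure $\overline\Lambda$ is a family of equally spaced parallel lines.
\item $\kappa=3$. The group $\Lambda$ is dense. This is the typical case.
\end{itemize}

\subsubsection*{Generalized points}
Let $\kappa\ge2$ and let $\Gamma$ be a coset of $\overline\Lambda$. A \emph{figure} is a finite union of nondegenerate compact convex polygons if $\kappa=3$, and of nondegenerate compact segments in $\Gamma$ if $\kappa=2$. Modulo sets of lower dimension, figures form a Boolean ring. Its ultrafilters will be called \emph{generalized points}. By Stone duality they form a locally compact, totally disconnected space, whose compact open subsets are exactly the figures.

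A generalized point has a \emph{base point}, the common point of its figures, and one may think of it as this point with an infinitesimal displacement. Every point of a figure is the base of a generalized point of that figure. The maps $T$ and $S$ act on generalized points, with clopen domains. Over a regular point they follow the usual orbit.

If $\kappa=3$, a generalized point lies on a definite side of every line. Then $T$ is a homeomorphism of the whole generalized exterior of $Q$, and its orbits are one-sided limits of regular orbits.

\section{Bounded orbits}

Our main result is the following trichotomy.

\begin{theorem}\label{th:main}
Every regular orbit of the outer billiard about a convex quadrilateral is of exactly one of the following types.
\begin{enumerate}
\item[(i)] It is periodic.
\item[(ii)] Its closure is a finite union of polygons $(\kappa=3)$ or of parallel segments $(\kappa=2)$. The forward and backward orbits of every regular point of this closure are dense in it.
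\item[(iii)] It is unbounded both in forward and in backward time.
\end{enumerate}
If $\kappa=3$, the regular points with bounded orbits form a relatively open set. Moreover, the orbits contained in a given bounded region then have only finitely many periods, and only finitely many closures of type {\rm(ii)}.
\end{theorem}

Examples 1 and 2 show that all three types occur. Example 3 shows that the theorem fails for pentagons.

The finiteness in Theorem \ref{th:main} makes boundedness a condition on finitely many iterates. Fix a square $K=[-\ell,\ell]^2$ with $\ell\in\mathbb N$, and put
\[
h(A,B)=\sup\{|T^kz|:\ z\in K \text{ regular},\ k\ge0\}.
\]

\begin{theorem}\label{th:transfer}
Let $A,B$ be algebraically independent over $\mathbb Q$. The following are equivalent.
\begin{enumerate}
\item[(a)] Some generalized orbit starting in $K$ is unbounded.
\item[(b)] $h(A,B)=\infty$.
\item[(c)] $h(A',B')\to\infty$ as $(A',B')\to(A,B)$.
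\item[(d)] $h$ is unbounded on the rational points of every neighborhood of $(A,B)$.
\end{enumerate}
\end{theorem}

In particular, if $h=\infty$ on a dense subset of an open set of parameters, then (a) holds at \emph{every} algebraically independent point of that open set.

At resonant parameters we can say more. Put $\alpha=1-A$ and $\beta=1-B$. For positive integers $p,q$ with $p$ odd, consider the arc
\begin{equation}\label{eq:arc}
p\alpha(1-\alpha+\beta)=q\beta(1-\alpha-\beta),\qquad \alpha,\beta>0,\qquad \alpha+\beta\le\frac1{6(p+q)}.
\end{equation}

\begin{theorem}\label{th:arcs}
Suppose that \eqref{eq:arc} holds and $\kappa=3$. Then every regular orbit is periodic or unbounded in both directions. The generalized orbit that starts at $v_0$, displaced into the quadrant $x>0>y$, is unbounded.
\end{theorem}

\begin{remark}\rm
All but countably many points of each arc have $\kappa=3$, because the conic contains no line. Otherwise its equation would have the factor $p\alpha-q\beta$. But the quadratic part $-p\alpha^2+(p+q)\alpha\beta+q\beta^2$ equals $2p^2q$ at $(q,p)$.
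\end{remark}

\begin{remark}\rm
The arcs become dense near the square. On \eqref{eq:arc} we have $\alpha/s=q/(p+q)+O(s)$, where $s=\alpha+\beta$. Taking $p+q=\lfloor 1/(6s)\rfloor$, we see that every table with small $s$ lies within $O(s^2)$ of an arc.
\end{remark}

\section{Proof of Theorem \ref{th:main}.}

The case $\kappa=1$ is clear, so let $\kappa\ge2$. By \eqref{eq:step}, an $S$-orbit reduced modulo $\Z^2$ walks along an orbit of the rotation by $w$, with steps $0,\pm1$. If the orbit is bounded, the remaining information is finite.

To state this, let $\Omega$ be a compact Hausdorff space, $\tau$ a minimal homeomorphism of $\Omega$ without periodic points, and $F$ a finite set. A \emph{walk} is an injective map $\varphi:E\to\Omega\times F$, defined on a clopen set $E\subset\Omega\times F$, of the form
\[
\varphi(\omega,i)=(\tau^{\rho}\omega,j),
\]
where $\rho\in\{-1,0,1\}$ and $j$ are locally constant functions of $(\omega,i)$. The accumulated sum of the $\rho$'s along an orbit is called the \emph{level}.

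\begin{lemma}\label{lm:coding}
Let $D=[-N,N)^2$ with $N\in\mathbb N$. Restrict $S$ to the generalized points of $\Gamma\cap D$ whose images are defined and lie in $D$. This restriction is a walk.
\end{lemma}

\begin{lemma}\label{lm:walk}
Let $E_\infty$ be the set of points at which all forward iterates of a walk $\varphi$ are defined. Then $E_\infty$ is clopen, and $\varphi$ maps it homeomorphically onto itself. It is the disjoint union of a clopen set on which $\varphi$ has finite order and of finitely many clopen minimal sets. On the minimal sets, the level tends to $+\infty$ in one time direction and to $-\infty$ in the other.
\end{lemma}

For elements of the topological full group of a minimal system, such a partition is known; see Reid \cite{R}. We need it for partially defined maps, and we prove it in the next section.

Now let $z$ be a regular point with bounded forward orbit. Choose $D$ containing this forward orbit in its interior, and take $\Gamma=z+\overline\Lambda$. Every generalized point $\zeta$ based at $z$ belongs to $E_\infty$. By Lemma \ref{lm:walk}, the backward orbit is bounded as well. The same argument applies to $S^{-1}$, so either the whole orbit is bounded or (iii) holds.

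If the orbit is bounded and not periodic, then $\zeta$ lies in a compact open $S$-minimal set $M$. Thus $M\cup TM$ is a finite union of polygons or segments, and it is minimal for $T$. Passing to base points gives (ii).

Let $\kappa=3$. The complement of $E_\infty$ in $D$ is a figure with no generalized point based at $z$. Hence it misses a neighborhood of $z$, which proves openness. The finiteness assertions follow from Lemma \ref{lm:walk}, applied to a square containing the given region. \qed

\section{Proofs}

\subsection*{Proof of Lemma \ref{lm:coding}}
\begin{proof}
Let $\Omega$ be the space of generalized points of the compact set $\Gamma/\Z^2$, and let $\tau$ be the translation by $w$. It has no periodic points, since $\kappa\ge2$. Every orbit of this translation is dense in $\Gamma/\Z^2$. So finitely many translates of the relative interior of any nonempty figure cover $\Gamma/\Z^2$, and $\tau$ is minimal.

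Let $F$ be the set of half-open unit squares that tile $D$. The generalized points of $\Gamma\cap D$ are identified with $\Omega\times F$. The map $S$ is injective and has finitely many polygonal domains of continuity. By \eqref{eq:step}, its restriction has the required form.
\end{proof}

\subsection*{Proof of Lemma \ref{lm:walk}}
\begin{proof}
For $\omega\in\Omega$, form the directed graph $G_\omega$ with vertex set $\Z\times F$ and an arrow $(r,i)\to(r+\rho,j)$ whenever $\varphi(\tau^r\omega,i)=(\tau^{r+\rho}\omega,j)$. We call $r$ the level of the vertex $(r,i)$. Each vertex has at most one incoming and one outgoing arrow. The components of $G_\omega$ are the orbits of $\varphi$ over the $\tau$-orbit of $\omega$.

\smallskip
{\bf Crossings.} A \emph{crossing} of an interval $I=[r_1,r_2]$, with integers $r_1<r_2$, is a directed path with one end on each of the levels $r_1,r_2$ and all other vertices strictly between them. Let $\nu(\omega,I)$ be the number of crossings. Distinct crossings of $I$ share no arrow. If $I\subset J$, every crossing of $J$ contains a crossing of $I$ in the same direction. Hence $\nu(\omega,J)\le\nu(\omega,I)$.

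Let $\nu_0$ be the least value of $\nu$, attained for some $\omega_0$ and $I_0$. The set where $\nu(\cdot,I_0)=\nu_0$ is open, so every $\tau$-orbit visits it with bounded gaps. Therefore there is $L$ such that
\[
\nu(\omega,I)=\nu_0\qquad\text{for all $\omega$ and all $I$ of length at least $L$.}
\]
For such $I$ and any $J\supset I$, it follows that each crossing of $I$ extends to a crossing of $J$, and that each crossing of $J$ contains exactly one crossing of $I$.

\smallskip
{\bf Components.} Call a component \emph{long} if it contains a crossing of an interval of length $L$. Extending this crossing to larger and larger intervals, we see that a long component is a two-sided infinite path whose level runs from one infinity to the other. It crosses each interval of length $L$ exactly once.

Every other component has at most $L|F|$ vertices, and is a cycle or a finite path. Hence $E_\infty$ is the domain of $\varphi^{L|F|}$, and it is clopen. It consists of the cycles and the long components, so $\varphi$ maps it onto itself. The points on cycles have bounded periods and form a clopen set. Thus the set $E_*$ of points on long components is clopen too.

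\smallskip
{\bf Minimality.} Let $W\subset E_*$ be the set of points that never return to their level. A long path moves $L$ levels away within $2L|F|$ steps, and after that it cannot return. So $W$ is clopen. Each long component has exactly one vertex of $W$ on each level.

Let $M\subset E_*$ be closed and invariant, and put
\[
m(\omega)=\#\{i:(\omega,i)\in M\cap W\}.
\]
This is the number of long components of $G_\omega$ that lie in $M$, so it is $\tau$-invariant. It is also upper semicontinuous, and hence constant by minimality of $\tau$.

Since $M\cap W$ is closed, its fibers near $\omega$ are contained in its fiber at $\omega$. They have the same cardinality, so they coincide with it. Thus $M\cap W$ is open, and so is $M=\bigcup_{k\in\Z}\varphi^k(M\cap W)$.

We have shown that every closed invariant subset of $E_*$ is open. Consequently every orbit closure in $E_*$ is minimal, and by compactness there are finitely many of them.
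\end{proof}

\subsection*{Proof of Theorem \ref{th:transfer}}
\begin{proof}
A finite piece of a generalized orbit is followed by an open set of points, and regular points are dense. This gives (a)$\Rightarrow$(b). A finite piece of a regular orbit persists under small changes of the table and of the initial point, which gives (b)$\Rightarrow$(c). The implication (c)$\Rightarrow$(d) is obvious.

Suppose that (a) fails. The open sets $E_\infty$ for growing squares $D$ cover the compact space of generalized points of $K\setminus Q$, so one of them contains it. By Lemma \ref{lm:walk}, all these points return to $K$ within a bounded number $k$ of steps. Therefore
\begin{quote}
$(*)$ there is no interior point $z$ of $K\setminus Q$ such that $Tz,\dots,T^kz$ are all defined and lie outside $K$.
\end{quote}
This is a first-order statement about $(A,B)$ with rational coefficients. By the Tarski--Seidenberg theorem, it is equivalent to a Boolean combination of sign conditions on finitely many polynomials over $\mathbb Q$. No nonzero polynomial over $\mathbb Q$ vanishes at $(A,B)$. Hence $(*)$ holds throughout a neighborhood of $(A,B)$.

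For a table in this neighborhood, almost every orbit starting in $K$ is regular and avoids $\partial K$, so it returns to $K$ at least once in every $k$ steps. One step changes $|z|$ by at most $\sqrt2$. Thus almost every such orbit, and by approximation every regular one, stays within $\sqrt2(\ell+k)$ of the origin. So (d) fails.
\end{proof}

\subsection*{Proof of Theorem \ref{th:arcs}}
The plan is to reduce a first return map to an integer recurrence, and to find a sign that the recurrence preserves. This sign plays the role of the wall in Schwartz's Hexagrid Theorem for kites. The displaced vertex is the analogue of his fundamental orbit \cite{S2}.

Put $a=\alpha/B$ and $b=\beta/A$. These numbers are irrational because $\kappa=3$, and
\[
A(1-ab)=1-a,\qquad B(1-ab)=1-b.
\]
The sides $v_1v_2$ and $v_2v_3$ lie on the lines $f=\frac12$ and $g=\frac12$, where
\[
f=x+ay,\qquad g=y+bx,\qquad f(w)=g(w)=1.
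\]
Let $\Sigma$ be the set of generalized points outside $Q$ with $x>0$ and $|g|<\frac12$. Define $\Psi$ on $\Sigma$ by five successive moves:
\begin{enumerate}
\item add the integer multiple of $(0,1)$ that makes $0<y<1$;
\item add the integer multiple of $(-1,1)$ that makes $0<x<1$;
\item replace $z$ by $(1,0)-z$;
\item add the integer multiple of $(1,0)$ that makes $|f|<\frac12$;
\item add the integer multiple of $w$ that makes $|g|<\frac12$.
\end{enumerate}
This is half a turn of the pinwheel map of \cite{VS,Ko,GS,S3}. The next statement is proved in the appendix.

\begin{proposition}\label{pr:return}
Every generalized orbit enters $\Sigma$ in forward time. The map $\Psi$ sends $\Sigma$ injectively into itself, and at each point it equals a positive odd power of $T$.
\end{proposition}

{\bf The recurrence.} Let $\zeta_0\in\Sigma$ be based at a point of $\Lambda$, and let $\zeta_t=\Psi^t\zeta_0$. The base point of $\zeta_t$ is
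\[
(Z_{t-1},-Y_{t-1})+X_tw
\]
with unique integers $X_t,Y_{t-1},Z_{t-1}$. Let $(\sigma_x,\sigma_y)$ record the sides of the vertical and horizontal lines through the base point on which $\zeta_t$ lies. Both signs are reversed at each application of $\Psi$.

After move (1), $y=\lambda\in[0,1]$ with $\lambda\equiv BX_t$ modulo $1$. After move (2), $x=\lambda'\in[0,1]$ with $\lambda'\equiv AX_t$, and $y=Z_{t-1}+AX_t+\lambda-\lambda'$. After move (4) the base point is $(Z_t,-Y_t)-X_tw$. Evaluating $y$ and $f$ there, and $g$ after move (5), we obtain
\begin{equation}\label{eq:rec}
\begin{cases}
Y_t=Z_{t-1}+(A-B)X_t+\eps_3(t)+\eps_4(t),\\
Z_t=X_t+aY_t+\eps_1(t),\\
X_{t+1}=Y_t-bZ_t+\eps_2(t).
\end{cases}
\end{equation}
Here $\eps_3=\lambda-\frac12$, $\eps_4=\frac12-\lambda'$, and all $|\eps_i|\le\frac12$. Writing $[\,\cdot\,]$ for the nearest integer, we have
\begin{equation}\label{eq:round}
\begin{gathered}
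Z_t-X_t=[aY_t],\qquad Y_t-X_{t+1}=[bZ_t],\\
Y_t-Z_{t-1}=
\begin{cases}
\lfloor AX_t\rfloor-\lfloor BX_t\rfloor,& X_t\ne0,\\
(\sigma_x-\sigma_y)/2,& X_t=0.
\end{cases}
\end{gathered}
\end{equation}
Eliminating $Z_t$ from \eqref{eq:rec} gives
\begin{equation}\label{eq:X}
X_{t+1}-X_t=(1-ab)Y_t-(1+b)X_t-b\eps_1(t)+\eps_2(t).
\end{equation}

Merge the three sequences into one, and take its differences over one application of $\Psi$:
\[
n_{3t}=X_t,\quad n_{3t+1}=Y_t,\quad n_{3t+2}=Z_t,\qquad d_j=n_{j+3}-n_j.
\]
By \eqref{eq:round},
\begin{equation}\label{eq:zero}
d_j=0\ \Longrightarrow\ d_{j+1}=d_{j-1}.
\end{equation}
The only possible exception is the case $j=3t$, $X_t=X_{t+1}=0$, $\sigma_x\neq\sigma_y$.

\begin{proposition}\label{pr:wall}
If \eqref{eq:arc} holds, then $d_jd_{j+1}\le0$ for all $j$.
\end{proposition}

\begin{proof}
Let $s=\alpha+\beta$. Then $s\le\frac1{12}$, so $A,B\ge\frac{11}{12}$ and $a,b\le\frac{12}{11}s\le\frac1{11}$. Put
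\[
R_{3t}=Y_t+BX_t,\qquad R_{3t+1}=AY_t+BZ_t,\qquad R_{3t+2}=Z_t+AX_{t+1}.
\]
By \eqref{eq:rec}, the increments of $R$ starting from $R_{3t}$ are
\[
B\eps_1(t),\qquad A\eps_2(t),\qquad \eps_3(t+1)+\eps_4(t+1).
\]
Let $j\in\{3t,3t+1,3t+2\}$. Set $t'=t$ in the first case and $t'=t+1$ in the other two. Then
\begin{equation}\label{eq:R}
R_{j+3}-R_j=B\eps_1(t')+A\eps_2+\eps_3(t+1)+\eps_4(t+1),
\end{equation}
where $\eps_2$ is taken at time $t$ or $t+1$. The right side has modulus at most $2-s/2$. The left side is a combination of $d_j$ and $d_{j+1}$ with coefficients at least $\frac{11}{12}$, whose sum is at least $2-s$.

Suppose that $d_j$ and $d_{j+1}$ are nonzero and have the same sign $\eta=\pm1$. Since $3\cdot\frac{11}{12}>2$, both equal $\eta$. Moreover, the right side of \eqref{eq:R} is within $s/2$ of its extreme value, so
\begin{equation}\label{eq:extreme}
\Bigl|\eps_1(t')-\frac\eta2\Bigr|\le\frac s{2B},\qquad
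\Bigl|\eps_3(t+1)-\frac\eta2\Bigr|\le\frac s2.
\end{equation}

Next, $|X_{t'+1}-X_{t'}|\le1$. For $j=3t$ and $j=3t+2$, this difference is $d_j$ and $d_{j+1}$ respectively. For $j=3t+1$, it is $\eta-([bZ_{t+1}]-[bZ_t])$, which equals $0$ or $\eta$. It follows that $|X_{t+1}-X_{t'}|\le1$ as well.

The equation in \eqref{eq:arc} is equivalent to $pa(1+b)=q\beta(1-ab)$. Together with \eqref{eq:X}, it gives
\begin{equation}\label{eq:res}
|paY_{t'}-q\beta X_{t'}|=\frac{pa}{1-ab}\bigl|(1-ab)Y_{t'}-(1+b)X_{t'}\bigr|\le\frac{2pa}{1-ab}.
\end{equation}
The number $U=\beta X_{t+1}+\frac12+\eps_3(t+1)$ is an integer. Hence so is
\[
p(Z_{t'}-X_{t'})-qU=(paY_{t'}-q\beta X_{t'})+q\beta(X_{t'}-X_{t+1})+p\eps_1(t')-q\eps_3(t+1)-\frac q2.
\]
By \eqref{eq:extreme} and \eqref{eq:res}, its distance from $\frac12\bigl(\eta(p-q)-q\bigr)$ is at most
\[
\frac{2pa}{1-ab}+q\beta+\frac{ps}{2B}+\frac{qs}2\le\Bigl(\frac{11}5+\frac6{11}\Bigr)ps+\frac32qs<3(p+q)s\le\frac12.
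\]
But $p$ is odd, so $\frac12\bigl(\eta(p-q)-q\bigr)\in\Z+\frac12$. This is a contradiction.
\end{proof}

Put $c_j=(-1)^jd_j$. If $c_j>0$, Proposition \ref{pr:wall} gives $c_{j+1}\ge0$. If $c_{j+1}=0$, then \eqref{eq:zero} gives $c_{j+2}=c_j>0$. The same holds with the opposite sign. Thus \emph{the sequence $c_j$ cannot change sign as long as \eqref{eq:zero} applies}.

\smallskip
{\bf Bounded generalized orbits are periodic.} Suppose not. By Lemma \ref{lm:walk} there is a figure $M$ that is minimal for $S$. Since $\Lambda$ is dense, $M$ contains a generalized point $\zeta$ based in $\Lambda$ with $\sigma_x=\sigma_y$. For this orbit, \eqref{eq:zero} has no exceptions.

Along the $S$-orbit of $\zeta$, the coefficient of $w$ is the level, so it runs from one infinity to the other. The same is true for $T\zeta$, because $T$ changes this coefficient from $r$ to $-r$ or $1-r$. By compactness, the time needed to enter $\Sigma$ is bounded on $M$.

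Take for $\zeta_0$ the first point of $\Sigma$ on the forward orbit of $S^{-k}\zeta$, with $k$ large. The points $\zeta_{2t}$ move forward along one $S$-orbit. So $|X_0|$ is as large as we wish, and $X_{2t}$ tends to infinity with the sign opposite to that of $X_0$.

The number $R_{3t-1}$ is the $x$-coordinate of $\zeta_t$, so $R$ is bounded independently of $k$. We can rewrite \eqref{eq:X} as
\[
X_{t+1}+X_t=(1-ab)R_{3t}-b\eps_1(t)+\eps_2(t).
\]
Hence $c_{6t}=-2X_{2t}+O(1)$ changes sign, which is impossible. Together with Theorem \ref{th:main}, this proves the first assertion.

\smallskip
{\bf The vertex orbit is unbounded.} Let $\zeta_0$ be based at the origin, with signs $(+,-)$. It belongs to $\Sigma$. If its orbit were bounded, it would be finite. By injectivity, $\zeta_0$ would then be $\Psi$-periodic, with an even least period $P$. We extend all sequences periodically to negative indices.

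If $\zeta_t$ is based at the origin, then $\sigma_x=+$, because $\zeta_t\in\Sigma$. So $t$ is even and $\zeta_t$ is a translate of $\zeta_0$ by the zero vector. Thus $P$ divides $t$.

Suppose that $X_t=X_{t+1}=0$. Then $Z_t=[aY_t]$ and $Y_t=[bZ_t]$. Since $a,b<\frac12$, this forces $Y_t=Z_t=0$, so $\zeta_{t+1}$ is based at the origin. Therefore \eqref{eq:zero} can fail only for $j\equiv-3$ modulo $3P$.

We have $X_0=Y_{-1}=Z_{-1}=0$, and hence $X_{-1}=0$. The last line of \eqref{eq:round}, with signs $(+,-)$ at $t=0$ and $(-,+)$ at $t=-1$, gives $Y_0=1$ and $Z_{-2}=1$. Thus
\[
c_{-2}=Y_0-Y_{-1}=1,\qquad c_{-4}=Z_{-1}-Z_{-2}=-1.
\]
The first equality implies that $c_j\ge0$ for $-2\le j\le3P-4$. But $c_{3P-4}=c_{-4}=-1$. This contradiction completes the proof of Theorem \ref{th:arcs}. \qed

\begin{remark}\rm
The vertex orbit is singular. Its unboundedness shows that regular orbits starting arbitrarily close to $v_0$ go arbitrarily far. We have not proved that a single regular orbit is unbounded for these tables.
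\end{remark}

\begin{remark}\rm
The resonance is used only to exclude the nearly extreme values \eqref{eq:extreme}. We do not know how to control them for a general table. In particular, we do not know whether orbits of type (ii) ever occur when $\kappa=3$.
\end{remark}

\appendix
\section{}

Here we prove Proposition \ref{pr:return}. Far from the table it is the standard pinwheel construction, and Schwartz \cite{S3} relates the pinwheel map to outer billiards in the whole plane. For quadrilaterals a direct verification is short. All points below are generalized points, and we use only that $0<a,b<1$.

The map $T$ is the reflection in $v_i$ on the cone $C_i$, where
\begin{gather*}
C_0=\{x>0,\ y<0\},\qquad C_1=\{y>0,\ f>\tfrac12\},\\
C_2=\{f<\tfrac12,\ g>\tfrac12\},\qquad C_3=\{g<\tfrac12,\ x<0\}.
\end{gather*}
Composing two reflections, we find
\begin{equation}\label{eq:S}
Sz-z=
\begin{cases}
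(1,0),& z\in C_0,\ f<-\frac12,\\
w,& z\in C_0,\ f>-\frac12,\ g<-\frac12,\\
(0,1),& z\in C_0,\ g>-\frac12,\\
(-1,1),& x>1,\ y>0.
\end{cases}
\end{equation}

Let $z\in\Sigma$, so that $y<\frac12$. The last two lines of \eqref{eq:S} show that moves (1) and (2) are nonnegative powers of $S$. They end at a point $z_2\notin Q$ with $0<x<1$ and $y>0$. This point lies in $C_1$ or in $C_2$.

\smallskip
{\bf Case $z_2\in C_1$.} Move (3) is $T$, and it gives a point of $C_0$ with $f<\frac12$. The first line of \eqref{eq:S} performs move (4). At its end we are still in $C_0$, and $g=bf+(1-ab)y<\frac12$. As long as $g<-\frac12$ and $x>0$, we have $y<0$. So the second line of \eqref{eq:S} performs move (5), which ends in $\Sigma$.

\smallskip
{\bf Case $z_2\in C_2$.} Here $0<f(z_2)<\frac12$, so moves (3) and (4) lead to $-z_2$, where $g<-\frac12$. The first addition of $w$ in move (5) gives $w-z_2=Tz_2$. This point has $f>\frac12$ and $g<\frac12$. It also has $x>0$, since $x<A/2$ on $C_2$. The second line of \eqref{eq:S} performs the rest of move (5), which again ends in $\Sigma$.

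\smallskip
In both cases $\Psi z$ is the image of $z$ under a positive odd power of $T$.

The same steps lead to $\Sigma$ from any point outside $Q$ with $x>0$. If $y>0$, start with move (2). If $y<0$ and $g>-\frac12$, start with move (1). Otherwise use the first line of \eqref{eq:S} until $f>-\frac12$, and then either move (1) or the second line. A point with $x<0$ is sent by $T$ to a point with $x>0$. So every orbit enters $\Sigma$.

Finally, moves (1), (2), (4), (5) start in strips of unit width for $g$, $y$, $x$, $f$ respectively. The vector used in each move changes the corresponding function by exactly $1$. Hence each move is injective, and so is $\Psi$. \qed

\end{document}
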